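# Calibrated learning takes time exponential in the square root of the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors in the exponent, how many rounds a forecaster needs to become $\varepsilon$-calibrated against an adversary with $d$ possible outcomes. The answer is $\exp(\widetilde\Theta(\min\{1/\varepsilon,\sqrt d\}))$. At accuracy $1/d$, the previous bounds were $\exp(\Omega(d^{1/14}))$ and $\exp(O(d\log d))$. For $\varepsilon\ge d^{-0.49}$ we obtain the sharp answer $d^{\Theta(1/\varepsilon)}$. The results give the worst-case convergence time for learning with cumulative prospect theoretic preferences. They also give a subexponential horizon for high-accuracy swap regret over any $d$-dimensional strategy set.

## 1. Introduction

Foster and Vohra [1] showed that if players best respond to calibrated forecasts, their empirical play converges to the set of correlated equilibria. Phade and Anantharam [2] extended this to players with cumulative prospect theory (CPT) preferences, for whom no-regret learning can be impossible. This paper determines how long calibration takes. Its dependence on the number of outcomes was raised in [3, 4].

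Let $\Delta\subset\mathbb R^d$ be the probability simplex. In round $t$ a randomized forecaster chooses $p_t\in\Delta$. An adversary, who sees earlier rounds but not $p_t$, chooses $y_t\in\{e_1,\dots,e_d\}$. The calibration error is
$$\mathrm{Cal}_T=\frac1T\sum_p\Big\|\sum_{t:\,p_t=p}(y_t-p)\Big\|_1 .$$
Let $T(d,\varepsilon)$ be the least $T$ for which some forecaster guarantees $\mathbb E\,\mathrm{Cal}_T\le\varepsilon$.

### Previous results

| Bound on $T(d,\varepsilon)$ | Source |
|---|---|
| $\le(1/\varepsilon)^{O(d)}$ | Foster and Vohra [1] |
| $\le d^{\widetilde O(1/\varepsilon^2)}$ | Peng [5]; see also [6] |
| $\le d^{O(1/\varepsilon)}$ | Fishelson and Mohri [7] |
| $\ge d^{\widetilde\Omega(\log(1/\varepsilon))}$ for $\varepsilon>2^{-d^{1/3}}$ | Peng [5] |
| $\ge\exp(\Omega(\min\{d^{1/14},\varepsilon^{-1/6}\}))$ | Fishelson, Golowich, Mohri and Schneider [6], using [8] |

All these upper bounds are at least exponential in $d$ once $\varepsilon\le1/d$.

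### New results

Throughout, $C$ and $c$ denote positive absolute constants whose values may change.

**Theorem 1.** For $d\ge2$ and $0<\varepsilon\le1/2$,
$$T(d,\varepsilon)\le\exp\big(C\sqrt d\,\log^{26}(d/\varepsilon)\big).$$
This holds even if the adversary may choose any $y_t\in\Delta$.

**Theorem 2.** Let $H,k\ge1$ and $K\ge2$ be integers with $64H^2K\le d$. For every $T\le K^{Hk}$, there is an oblivious adversary against which every forecaster has $\mathbb E\,\mathrm{Cal}_T\ge(700H)^{-k}$.

**Corollary 3.** Suppose $d\ge C$ and $\varepsilon\le c$.

1. $c\min\{1/\varepsilon,\sqrt d\}\le\log T(d,\varepsilon)\le C\min\{1/\varepsilon,\sqrt d\}\log^{26}(d/\varepsilon)$.
2. For fixed $\alpha>0$ and $\varepsilon\ge d^{-1/2+\alpha}$, we have $T(d,\varepsilon)=d^{\Theta(1/\varepsilon)}$.
3. For $\varepsilon\le d^{-1/2}$, we have $T(d,\varepsilon)\ge(1/\varepsilon)^{c\sqrt d/\log d}$.

*Proof.* If $\varepsilon\ge d^{-1/2}$, apply Theorem 2 with $k=1$, $H=\lfloor1/(701\varepsilon)\rfloor$ and $K=\lfloor d/(64H^2)\rfloor$. This gives $T(d,\varepsilon)\ge(2\varepsilon^2d)^{c/\varepsilon}$. If $\varepsilon\le d^{-1/2}$, take $K=2$, $H=\lfloor\sqrt d/701\rfloor$ and $k=\lfloor\log(1/\varepsilon)/\log\sqrt d\rfloor$. The upper bounds are Theorem 1 and the bound $d^{O(1/\varepsilon)}$ of [7]. ∎

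Part 3 shows that, for fixed $d$, the cumulative error is at least of order $T^{1-O(\log d/\sqrt d)}$. The optimal exponent therefore tends to $1$ as $d$ grows. For comparison, the lower bound known for binary outcomes is $T^{0.54389}$ [9].

The forecaster in Theorem 1 solves a very large linear program, so the theorem bounds rounds and not running time. The exponent $26$ is not optimized. For fixed $d$ and $\varepsilon\to0$, a gap remains between part 3 and the classical upper bound.

**Notation.** We write $|\cdot|$ for the Euclidean norm, $\operatorname{dist}$ for $\ell_1$ distance, and $|x|_P^2=x^\top Px$. For matrices, $\|\cdot\|_*$ is the sum of the singular values and $\|\cdot\|_F$ is the Frobenius norm.

## 2. The lower bound

Our basic sequence is a simplified form of Peng's tree construction [5]. His analysis loses a factor at each level of the tree. We analyze all levels at once and then iterate the whole construction.

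Take a complete $K$-ary tree of depth $H$, with leaves numbered from left to right. Give each non-root vertex an independent uniform label in $\{1,\dots,d\}$. Let $u_j\in\Delta$ be the average of the $H$ basis vectors indexed by the labels on the path to leaf $j$.

At stage $j\ge0$, call the root and the vertices on the paths to leaves $1,\dots,j$ *exposed*. At most $HK$ unexposed vertices have an exposed parent. Let $S_j$ be the set of their labels. Writing $y(S)=\sum_{i\in S}y_i$, we have $u_i(S_j)\ge1/H$ for every $i>j$. Put $\gamma=1/(24H)$.

**Lemma 4.** Condition on the labels exposed at stage $j$, and fix an affine line $\mathcal L\subset\mathbb R^d$. With probability at least $7/8$, every $Y\ge0$ with $Y(S_j)\ge\|Y\|_1/(2H)$ satisfies $\operatorname{dist}(Y,\mathcal L)\ge\gamma\|Y\|_1$.

*Proof.* Let $V$ be the linear span of $\mathcal L$, so $\dim V\le2$. The set
$$I=\Big\{v\in V:\ \sum_i v_i=1,\ \operatorname{dist}(v,\Delta)\le3\gamma\Big\}$$
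is a segment, a point, or empty. Choose $z_1,z_2\in\Delta$ within $3\gamma$ of its endpoints, or arbitrarily if it is empty. Then
$$\mathbb E[z_1(S_j)+z_2(S_j)]\le2HK/d\le1/(32H).$$
So with probability at least $7/8$, this sum is less than $1/(4H)$. Assume this event.

Suppose $y\in\Delta$ is within $\gamma$ of some $v\in V$. Then $v/\sum_iv_i$ is within $2\gamma/(1-\gamma)\le3\gamma$ of $y$, and hence belongs to $I$. Thus $y$ is within $6\gamma$ of $[z_1,z_2]$, and $y(S_j)<1/(4H)+6\gamma=1/(2H)$. Apply the contrapositive to $y=Y/\|Y\|_1$. ∎

Call an adapted sequence $(y_t)$ in $\Delta$, on a finite filtered probability space, *$\theta$-hard* if the following holds. For every affine line $\mathcal L$ and all predictable weights $x_t\ge0$, the quantities
$$w=\sum_tx_t,\qquad Z=\min\Big\{\operatorname{dist}\Big(\sum_tx_ty_t,\mathcal L\Big),\,w\Big\}$$
satisfy $\mathbb EZ\ge\theta\,\mathbb Ew$. Every prefix of a $\theta$-hard sequence is $\theta$-hard.

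**Lemma 5.** The sequence $(u_j)$, with the filtration of exposed labels, is $1/(64H)$-hard. If there is a $\theta$-hard sequence of length $T$, there is a $\theta/(700H)$-hard sequence of length $K^HT$.

*Proof.* For the first claim, fix $x>0$. Let $t$ be the first time at which $x_1+\dots+x_t\ge x$, if there is one. This time is known at stage $t-1$. Apply Lemma 4 at that stage to the line $\mathcal L-\sum_{s<t}x_su_s$. If $w\ge2x$, the weight from time $t$ onward is at least $x$. Therefore
$$\mathbb P(Z\ge\gamma x)\ge\mathbb P(w\ge2x)-\tfrac18\mathbb P(w\ge x).$$
Integrating over $x$ gives $\mathbb EZ\ge\frac38\gamma\,\mathbb Ew$.

For the second claim, concatenate $K^H$ blocks. Block $j$ is $(u_j+y'_t)/2$ for $t\le T$, where $(y'_t)$ is a fresh independent copy of the hard sequence. The labels on path $j$ are exposed when block $j$ starts.

Let $w_j$ be the weight placed on block $j$. Let $D_j$ be the distance from $\mathcal L$ of the weighted sum through block $j$. Put $X_j=\min\{D_j,w_j\}$ and $X=\sum_jX_j\le w$.

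The linear map $Y\mapsto\frac12(Y+(\sum_iY_i)u_j)$ has inverse $Y\mapsto2Y-(\sum_iY_i)u_j$, whose $\ell_1$ operator norm is at most $3$. Condition on the start of block $j$ and pull the translated line back through this map. Hardness gives $\mathbb EX_j\ge\frac\theta3\mathbb Ew_j$.

Now fix $x>0$ and stop at the first $j$ with $X_1+\dots+X_j\ge x$. Let $m$ be the total weight after block $j$. If $X\ge3x$, then $D_j+m\ge2x$. There are two cases.

- If $m\le x/2$, the final distance is at least $D_j-m\ge x$.
- If $m>x/2$, the final distance is at least $\gamma x/2$ on the event of Lemma 4 for the translated line. This uses that all later points have $y(S_j)\ge1/(2H)$.

Hence $\mathbb P(Z\ge\gamma x/2)\ge\mathbb P(X\ge3x)-\frac18\mathbb P(X\ge x)$. Integrating,
$$\mathbb EZ\ge\frac{5\gamma}{48}\,\mathbb EX\ge\frac{\theta}{700H}\,\mathbb Ew.\qquad∎$$

*Proof of Theorem 2.* Lemma 5 gives a $(700H)^{-k}$-hard sequence $(y_t)$ of length $T$. Given this sequence, draw independent outcomes $o_t\in\{e_1,\dots,e_d\}$ with means $y_t$.

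Fix the forecaster's random seed, so that only finitely many forecasts can occur. The weight $x_{p,t}=\mathbb P(p_t=p\mid y_1,\dots,y_T)$ depends only on $y_1,\dots,y_{t-1}$. By Jensen's inequality and hardness for the line $\mathbb Rp$,
$$\mathbb E\Big\|\sum_{t:\,p_t=p}(o_t-p)\Big\|_1\ge\mathbb E\Big\|\sum_tx_{p,t}(y_t-p)\Big\|_1\ge(700H)^{-k}\,\mathbb E\sum_tx_{p,t}.$$
Sum over $p$ and average over the seed. ∎

## 3. The upper bound: reduction to martingales

Put $L=\log(d/\varepsilon)$. By decreasing $\varepsilon$ by a constant factor, we may assume that $L$ exceeds any required absolute constant. In Sections 3–5 we use
$$\lambda=\sqrt d,\qquad n=\lceil\lambda L^{24}\rceil,\qquad T=\lceil e^{\lambda L^{26}}\rceil,\qquad\delta=e^{-10L},\qquad\eta=\delta^5 .$$
Each of $d$, $n$ and $1/\varepsilon$ is at most $e^L$.

Consider a random sequence $y_1,\dots,y_T$ in a finite subset of $\Delta$, with natural filtration $(\mathcal F_t)$. A *history* $a$ is a prefix of positive probability, and $|a|$ is its length.

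**Proposition 6.** Let $g_1,\dots,g_T$ be $\mathcal F_T$-measurable vectors in $[-1,1]^d$ with $\mathbb E[g_s\mid\mathcal F_{s-1}]=0$. Call a history $a$ of length $t-1<T$ *separated* if
$$\mathbb E[\langle g_s,y_t\rangle\mid a]\ge\varepsilon\quad\text{for all }s\le t.$$
Then the expected number of separated histories visited is less than $\varepsilon T$.

We first deduce Theorem 1. As in Hart's proof of calibration [10], the argument uses minimax duality.

*Proof of Theorem 1.* Fix a finite $\varepsilon$-net $\mathcal Y$ of $\Delta$ in $\ell_1$, and consider the following game. At step $t$ the player opens account $t$ and announces a target $r_t\in\mathbb R^d$ for it. She also chooses a probability vector $(x_{s,t})_{s\le t}$ over the open accounts. Then $y_t\in\mathcal Y$ is revealed. Her loss is
$$\sum_s\|Y_s-r_s\|_1,\qquad\text{where } Y_s=\sum_{t\ge s}x_{s,t}y_t .$$

The worst-case loss of a deterministic strategy is the maximum of $\mathbb E\sum_s\langle g_s,Y_s-r_s\rangle$ over laws $\mathbb P$ on $\mathcal Y^T$ and functions $g_s:\mathcal Y^T\to[-1,1]^d$. This expression is affine in the strategy. It is linear in the variables $(\mathbb P(\omega),\mathbb P(\omega)g_s(\omega))$, which range over a polytope. By linear programming duality, we may fix $(\mathbb P,g)$ first.

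The infimum over the targets is $-\infty$ unless $\mathbb E[g_s\mid\mathcal F_{s-1}]=0$ for every $s$. In that case the minimum over the weights is
$$\mathbb E\sum_t\min_{s\le t}\mathbb E[\langle g_s,y_t\rangle\mid\mathcal F_{t-1}]<2\varepsilon T,$$
by Proposition 6. So some strategy always has loss at most $2\varepsilon T$.

Let $p_s\in\Delta$ be the normalized positive part of $r_s$, chosen arbitrarily if that part is zero. Put $w_s=\sum_tx_{s,t}=\|Y_s\|_1$. Since $Y_s\ge0$,
$$\|Y_s-w_sp_s\|_1\le2\|Y_s-r_s^+\|_1\le2\|Y_s-r_s\|_1 .$$

Now divide $BT$ forecasting rounds into $T$ blocks of length $B=\lceil2d/\varepsilon^2\rceil$. In each round of block $t$, choose account $s$ with probability $x_{s,t}$ and forecast $p_s$. After the block, give the strategy a point $y_t\in\mathcal Y$ within $\varepsilon$ of the block's mean outcome.

For account $s$, the difference between its sampled and its weighted sum of forecast errors is a martingale. Its expected squared Euclidean norm is at most $2B\,\mathbb Ew_s$. Since $\sum_sw_s=T$, these differences have total expected $\ell_1$ norm at most $T\sqrt{2dB}\le\varepsilon BT$. The net contributes at most $\varepsilon BT$ and the accounts at most $4\varepsilon BT$. Thus $\mathbb E\,\mathrm{Cal}_{BT}\le6\varepsilon$. Rescaling $\varepsilon$ proves the theorem. ∎

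**Plan for Proposition 6.** From now on, suppose the proposition fails. We construct $n$ nested time scales and follow the conditional expectations of a single $g_s$ through them. At each scale, the current conditional expectation has mean zero. It therefore falls short of $\varepsilon$ on part of the upcoming data, and the next martingale increment must repair the shortfall. Section 4 chooses the scales so that their data are well spread. Section 5 shows that only $\sqrt d\,L^{O(1)}$ such repairs are then possible.

## 4. Nested time scales

### 4.1 Stable populations

Fix a finite $\delta$-net $Q$ of $\Delta$ in $\ell_1$, with $1\le\log|Q|\le CdL$. For each history $a$ with $|a|<T$, choose $q(a)\in Q$ within $\delta$ of $\mathbb E[y_{|a|+1}\mid a]$.

A *population* $v=(\sigma,U)$ consists of a history $\sigma$ and a nonempty set $U$ of separated histories extending $\sigma$. A history counts as an extension of itself. The occupation measure, size and law of $v$ are
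$$\mu_v=\sum_{a\in U}\mathbb P(a\mid\sigma)\,\mathbf 1_{q(a)},\qquad N_v=\mu_v(Q),\qquad\nu_v=\mu_v/N_v,$$
where $\mathbf 1_q$ is the unit mass at $q$. A *subpopulation* is a population $(\sigma',U')$ with $\sigma'$ extending $\sigma$ and $U'\subseteq U$. The *rank* of $a\in U$ is the number of its prefixes in $U$, including $a$ itself.

For a law $\nu$ on $Q$, let $\bar q(\nu)$ be its mean and $\operatorname{Ent}(\nu)$ its Shannon entropy, and put
$$\Sigma(\nu)=\int qq^\top d\nu+\delta^2I.$$
For a positive semidefinite matrix $P$, define
$$f_P(\nu)=\frac{\log\det\Sigma(\nu)+\int|q-\bar q(\nu)|_P^2\,d\nu}{\lambda}+\frac{\operatorname{Ent}(\nu)}{\log|Q|},\qquad\Phi_P(v)=f_P(\nu_v)-\log N_v .$$
The determinant term is in the spirit of outlier removal [11], and the entropy term in that of correlation rounding [12].

Call $v$ *$P$-stable* if no subpopulation has smaller $\Phi_P$, and $|q|_P^2\le3d$ on the support of $\nu_v$.

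**Lemma 7.** Let $v=(\sigma,U)$ be $P$-stable, with data $N,\nu,\bar q,\Sigma$.

1. On the support of $\nu$, we have $q^\top\Sigma^{-1}q\le6d$.
2. Every subpopulation, with data $N',\nu',\bar q'$, satisfies
$$N'\le eN,\qquad f_P(\nu')\le f_P(\nu)+1,\qquad|\bar q'-\bar q|_P^2\le\lambda\log(eN/N').$$
3. For every orthogonal projection $\Pi$ of rank at most $n$, we have $\nu\{q:|\Pi\Sigma^{-1/2}q|^2>4n\}<\delta$.
4. Suppose $\eta N\ge1$, and put $k=\lceil\eta N\rceil$. Let $\tau$ be the length of the visited element of $U$ of rank $k+1$. Let $\mu^\tau$ be the occupation measure of the population rooted there and containing all its extensions in $U$. If there is no such element, put $\tau=\infty$ and $\mu^\tau=0$. Then $X=\|\mu^\tau/N-\nu\|_1$ satisfies $\mathbb E[X\mid\sigma]\le\delta^2$.

*Proof.* On the support of $\nu$, define
$$\psi(q)=\frac{q^\top\Sigma^{-1}q+|q-\bar q|_P^2}{\lambda}+\frac{\log(1/\nu(q))}{\log|Q|}-\kappa,$$
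where $\kappa$ is chosen so that $\int\psi\,d\nu=0$. Then $\psi\ge-\kappa$ and $\kappa\le4\lambda+1$.

For a subpopulation, let $x_1,\dots,x_d$ be the eigenvalues of $\Sigma^{-1/2}\Sigma(\nu')\Sigma^{-1/2}$. Expanding the three terms of $f_P$ gives
$$f_P(\nu')=f_P(\nu)+\int\psi\,d\nu'-D,$$
where
$$D=\frac{\sum_i(x_i-1-\log x_i)+|\bar q'-\bar q|_P^2}{\lambda}+\frac{\mathrm{KL}(\nu'\|\nu)}{\log|Q|}.$$
Every term of $D$ is nonnegative. Stability says that
$$0\le D\le\int\psi\,d\nu'+\log(N/N').\tag{1}$$

Suppose the set $\{\psi>1\}$ has $\nu$-measure $u>0$. Necessarily $u<1$. Delete the histories $a$ with $\psi(q(a))>1$. The right side of (1) is then strictly less than $-\frac u{1-u}+\log\frac1{1-u}\le0$, a contradiction. Hence $\psi\le1$.

It follows that $q^\top\Sigma^{-1}q\le\lambda(1+\kappa)\le6d$, which is part 1. It also follows that $D\le\log(eN/N')$ and $f_P(\nu')\le f_P(\nu)+1$, which give part 2.

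For part 3, suppose the set has measure at least $\delta$, and restrict the population to it. Using $x\le2+2(x-1-\log x)$, we get the contradiction
$$4n<\int|\Pi\Sigma^{-1/2}q|^2d\nu'\le\max_{|I|\le n}\sum_{i\in I}x_i\le2n+2\lambda\log(e/\delta)\le4n.$$

For part 4, take all expectations given $\sigma$. Write $\mu^\tau/N=r\nu'$, so that $0\le r\le e$. When $r=0$, take $\nu'=\nu$. The measure $\nu-\mathbb E[r\nu']$ comes from the elements of rank at most $k$, so it is nonnegative and has mass $u\le2\eta$. Multiply (1) by $r$ and take expectations. Since $\mathbb Er=1-u$ and $\psi\ge-\kappa$,
$$\mathbb E[rD+r\log r-r+1]\le u(\kappa+1)\le C\eta\lambda.$$
Pinsker's inequality gives $D\ge\|\nu'-\nu\|_1^2/(2\log|Q|)$. Also $r\log r-r+1\ge(r-1)^2/(2e)$ on $[0,e]$. As $X\le r\|\nu'-\nu\|_1+|r-1|$, we obtain
$$\mathbb EX^2\le C\eta\lambda\log|Q|\le\delta^4.\qquad∎$$

### 4.2 The nest

Let $v_1^0$ be the population of all separated histories, rooted at the empty history. By assumption, its size is at least $\varepsilon T$. For $h=1,\dots,n$, do the following.

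First put
$$P_h=\frac1{2n}\sum_{j<h}\Sigma_j^{-1}.$$
Let $v_h=(\sigma_h,U_h)$ minimize $\Phi_{P_h}$ over the finitely many subpopulations of $v_h^0$. It is $P_h$-stable, by minimality and by Lemma 7(1) for the earlier populations. Write $N_h,\nu_h,\bar q_h,\Sigma_h$ for its data, and $k_h,\tau_h,\mu_h^\tau,X_h$ for the objects in Lemma 7(4).

Next let $v_{h+1}^0$ have root $\sigma_h$. Its elements are those $a\in U_h$ of rank at most $k_h$ for which $\mathbb E[X_h\mid a']\le\delta$ at every history $a'$ from $\sigma_h$ to $a$, inclusive.

We check inductively that the construction does not run out of rounds. By Doob's maximal inequality, with probability at least $1-\delta$ given $\sigma_h$, the conditional expectations of $X_h$ never exceed $\delta$. On that event $\tau_h<\infty$, since otherwise $X_h=1$. So $v_{h+1}^0$ has size at least $\eta N_h/2$. All its subpopulations have size at most $k_h\le N_h$.

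Replacing $P_h$ by $P_{h+1}$ increases the potential by at most $6d/(2n\lambda)\le1$. With Lemma 7(2), this gives
$$\Phi_{P_{h+1}}(v_{h+1})\le\Phi_{P_h}(v_h)+2+\log(2/\eta).$$
Every value of $f_{P_h}$ that occurs has absolute value at most $C\lambda L$. Hence $\log N_h\ge\log T-CnL$. In particular $\eta N_h\ge1$ at every step, as required. Also
$$N_1\ge\dots\ge N_n,\qquad\log(N_1/N_n)\le CnL.\tag{2}$$

### 4.3 One martingale across all scales

**From now on, condition on the history $\sigma_n$.** The data $N_h,\nu_h,\bar q_h,\Sigma_h,P_h$ are deterministic. For $h<n$, the history $\sigma_n$ extends $\sigma_h$ and is a prefix of an element of $v_{h+1}^0$. Thus $\tau_h>|\sigma_n|$ and $\mathbb EX_h\le\delta$. Both statements also hold for $h=n$.

Put $g=g_{|\sigma_n|+1}$, so that $\mathbb Eg=0$. Define
$$\mathcal G_0=\mathcal F_T,\qquad\mathcal G_h=\mathcal F_{\min\{T,\tau_1,\dots,\tau_h\}},\qquad G_h=\mathbb E[g\mid\mathcal G_h].$$
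Then $G_n,G_{n-1},\dots,G_0$, in that order, is a mean-zero martingale in $[-1,1]^d$. Every visit to $U_h$ precedes all of $\tau_1,\dots,\tau_{h-1}$. So when $\tau_h$ is finite, it is the minimum in the definition of $\mathcal G_h$.

**Lemma 8.** For each $h$ there is a $\mathcal G_{h-1}$-measurable random measure $\pi_h$ on $Q$, of mass at most $CL$, with the following properties.

1. $\mathbb E\big\|\mathbb E[\pi_h\mid\mathcal G_h]-\nu_h\big\|_1\le2\delta$.
2. For every $\mathcal G_h$-measurable random set $A\subseteq Q$,
$$\mathbb E\int_A(\langle G_{h-1},q\rangle-\varepsilon)\,d\pi_h\ge-CL\delta .$$
3. For every $j\le h$ and every $A\subseteq Q$, on every sample path,
$$\Big|\int_A(q-\bar q_j)\,d\pi_h\Big|_{P_j}^2\le CL^2\lambda\big(L+\log(N_j/N_h)\big).$$

*Proof.* For $i\ge1$, let *piece $i$* consist of the visited elements of $U_h$ with rank in $(ik_h,(i+1)k_h]$. Let $\rho_i$ be the length of its first element, or $T$ if the piece is empty. Put
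$$\mu_i=\mathbb E\Big[\sum_{a\in\text{piece }i}\mathbf 1_{q(a)}\ \Big|\ \mathcal F_{\rho_i}\Big],\qquad J=\lceil200L/\eta\rceil,\qquad\pi_h=\frac1{N_h}\sum_{i\le J}\mu_i .$$
If piece $i$ is empty, then $\mu_i=0$. Otherwise $\mu_i$ is the occupation measure of a subpopulation of $v_h$, of size at most $k_h$, rooted at the first element of the piece. So $\pi_h$ is $\mathcal G_{h-1}$-measurable and has mass at most $Jk_h/N_h\le CL$.

*Part 1.* Summed over all $i\ge1$, the measures $\mu_i$ have conditional expectation $\mu_h^\tau$ given $\mathcal G_h$. By Lemma 7(2), from any history the expected number of remaining visits to $U_h$ is at most $eN_h$. So the conditional probability of $\lceil6N_h\rceil$ further visits is at most $1/2$. Iterating, the pieces after $J$ have expected total size at most $2^{-\lfloor200L/7\rfloor}eN_h\le\delta N_h$. Now use $\mathbb EX_h\le\delta$.

*Part 2.* Let $V_i$ be the sum of $y_{|a|+1}$ over the elements $a$ of piece $i$ with $q(a)\in A$. Whether $a$ is included is determined by $a$, and $a$ is separated. Hence
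$$\mathbb E\langle g,V_i\rangle\ge\varepsilon\,\mathbb E\mu_i(A).$$
The vectors $V_i-\mathbb E[V_i\mid\mathcal F_{\rho_i}]$ are martingale differences with second moments at most $k_h^2$. Replacing each $V_i$ by its conditional expectation therefore changes $\mathbb E\langle g,\sum_{i\le J}V_i\rangle$ by at most $k_h\sqrt{dJ}\le\delta N_h$.

Moreover, $\mathbb E[V_i\mid\mathcal F_{\rho_i}]$ is within $\delta k_h$ of $\int_Aq\,d\mu_i$ in $\ell_1$. This proves the inequality with $g$ in place of $G_{h-1}$. Condition on $\mathcal G_{h-1}$ to finish.

*Part 3.* The restriction of $\mu_i$ to $A$ is either zero or the occupation measure of a subpopulation of $v_j$ of some size $x\le k_h$. By Lemma 7(2),
$$\Big|\int_A(q-\bar q_j)\,d\mu_i\Big|_{P_j}\le x\sqrt{\lambda\log(eN_j/x)}\le k_h\sqrt{\lambda\log(eN_j/k_h)} .$$
The second inequality holds because the middle expression increases on $(0,N_j]$. Sum over $i$, divide by $N_h$, and use $k_h\ge\eta N_h$. ∎

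## 5. Proof of Proposition 6

### 5.1 A matrix inequality

**Lemma 9.** Let $M$ be a real square matrix of order at most $n$. Let $\ell_h$ be the Euclidean norm of the part of column $h$ strictly below the diagonal. Suppose that, for every $k$, each $k\times k$ principal submatrix has a factorization $V^\top W$ with $\|V\|_*\|W\|_F\le\Gamma\sqrt k$. Then
$$\operatorname{tr}M\le48\sum_h\ell_h+48\,\Gamma(1+\log n).$$

*Proof.* Consider the diagonal entries with $M_{hh}>48\ell_h$. It suffices to show that the $k$-th largest of them, say $\theta$, is at most $48\Gamma/k$.

Take the principal submatrix on the $k$ largest such entries, and multiply column $h$ by $\theta/M_{hh}\le1$. The result still has a factorization $V^\top W$ with the stated bound. Write $V^\top W=R+E$, where $R$ is upper triangular with diagonal $\theta$ and $E$ is strictly lower triangular. Then $\|E\|_F\le\theta\sqrt k/48$.

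Write $s_i$ for the singular values in decreasing order. We use the standard inequalities $s_{i+j-1}(A+B)\le s_i(A)+s_j(B)$ and $s_{i+j-1}(AB)\le s_i(A)s_j(B)$. For $i\le k$ and $j=\lceil i/3\rceil$, they give
$$s_i(R)\le s_j(V)s_j(W)+s_j(E)\le\frac{\Gamma\sqrt k}{j^{3/2}}+\frac\theta{48}\sqrt{\frac kj}\le\Big(\frac{3k}i\Big)^{3/2}\Big(\frac\Gamma k+\frac\theta{48}\Big).$$
Take geometric means over $i$. Since $\det R=\theta^k$, $k^k/k!\le e^k$ and $(3e)^{3/2}<24$, we obtain $\theta\le24\Gamma/k+\theta/2$. ∎

We now build a random matrix whose expected trace is too large for this inequality.

### 5.2 The increment at each scale

Define
$$\xi_h=G_{h-1}-G_h,\qquad S_h(x)=\Big(\sum_{i>h}\langle\xi_i,x\rangle^2\Big)^{1/2},\qquad\beta_h=\varepsilon+\mathbb E\int|\langle G_h,q\rangle|\,d\nu_h .$$
The seminorm $S_h$ is $\mathcal G_h$-measurable, nonincreasing in $h$, and at most $2\sqrt n$ on $\Delta$. Also $\varepsilon\le\beta_h\le2$.

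Burkholder's weak-type inequality [13] states that a real martingale with final value $F$ and square function $S$ satisfies $\mathbb P(S>x)\le3\,\mathbb E|F|/x$. Apply it to $\langle G_n,q\rangle,\dots,\langle G_h,q\rangle$, and integrate over $\varepsilon\le x\le2\sqrt n$. This gives $\mathbb ES_h(q)\le\varepsilon+CL\,\mathbb E|\langle G_h,q\rangle|$. Together with Lemma 8(1), we get
$$\mathbb E\int S_h\,d\nu_h\le CL\beta_h,\qquad\mathbb E\int S_h\,d\pi_h\le CL\beta_h.\tag{3}$$

Let $A_h=\{q:\langle G_h,q\rangle<\varepsilon\}$. Every mean-zero variable $F$ satisfies
$$\mathbb E(\varepsilon-F)_+\ge\max\{\varepsilon,\tfrac12\mathbb E|F|\}\ge\tfrac13(\varepsilon+\mathbb E|F|).$$
Using Lemma 8(2) and then Lemma 8(1), we obtain
$$\mathbb E\int_{A_h}\langle\xi_h,q\rangle\,d\pi_h\ge\mathbb E\int(\varepsilon-\langle G_h,q\rangle)_+\,d\nu_h-CL\delta\ge\frac{\beta_h}4.\tag{4}$$

### 5.3 Selecting and centering the scales

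By the pigeonhole principle, there are $\beta\ge\varepsilon$ and at least $cn/L$ indices $h$ with $\beta\le\beta_h\le2\beta$. Let $\mathcal K$ be the first half of these indices in increasing order. Cut the second half into consecutive groups of $w=\lceil C_0L^4\rceil$ indices, discarding an incomplete group. The absolute constant $C_0$ is chosen below.

There are at least $cn/(Lw)$ groups. By (2), at least half of them satisfy
$$\log(N_{\rm first}/N_{\rm last})\le CL^2w.$$
Consider such a group, with first index $j$. By Cauchy–Schwarz, Jensen and (3), its other members satisfy
$$\sum_h\mathbb E|\langle\xi_h,\bar q_j\rangle|\le\sqrt w\,\mathbb ES_j(\bar q_j)\le CL\beta\sqrt w .$$
So at least $w/3$ of them have $\mathbb E|\langle\xi_h,\bar q_j\rangle|\le CL\beta/\sqrt w$. For each of these, put
$$z_h=\int_{A_h}(q-\bar q_j)\,d\pi_h .$$
Let $\mathcal I$ be the deterministic set of all indices $h$ obtained in this way. Then $|\mathcal I|\ge cn/L$. We record three estimates for $h\in\mathcal I$.

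First, subtracting $\bar q_j$ changes the left side of (4) by at most $CL^2\beta/\sqrt w$, with $C$ independent of $C_0$. For $C_0$ large enough,
$$\mathbb E\langle\xi_h,z_h\rangle\ge\beta/8.\tag{5}$$

Second, $S_h(z_h)\le\int S_h\,d\pi_h+CL\,S_j(\bar q_j)$. So (3) gives
$$\mathbb ES_h(z_h)\le CL^2\beta.\tag{6}$$

Third, every index in $\mathcal K$ is smaller than $j$. By the definition of $P_j$ and Lemma 8(3), on every sample path,
$$\frac1{|\mathcal K|}\sum_{i\in\mathcal K}|\Sigma_i^{-1/2}z_h|^2\le\frac{2n}{|\mathcal K|}\,|z_h|_{P_j}^2\le CL^9\lambda.\tag{7}$$

### 5.4 The combined size of the increments

Let $\Xi$ be the matrix with columns $\xi_h$ for $h\in\mathcal I$, and put
$$b=\frac1{|\mathcal K|}\sum_{i\in\mathcal K}\|\Sigma_i^{1/2}\Xi\|_* .$$
We claim that
$$\mathbb Eb\le CL\beta\sqrt n.\tag{8}$$

Fix $i\in\mathcal K$ and a sample path. Choose a matrix $O$ of operator norm at most $1$ with $\|\Sigma_i^{1/2}\Xi\|_*=\operatorname{tr}(O^\top\Sigma_i^{1/2}\Xi)$. By the definition of $\Sigma_i$, this trace equals
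$$\int\big\langle O^\top\Sigma_i^{-1/2}q,\ \Xi^\top q\big\rangle\,d\nu_i+\delta^2\operatorname{tr}(O^\top\Sigma_i^{-1/2}\Xi).$$
The matrix $O$ has rank at most $n$. By Lemma 7(3), $|O^\top\Sigma_i^{-1/2}q|\le2\sqrt n$ outside a set of $\nu_i$-measure at most $\delta$. On that set it is at most $\sqrt{6d}$, by Lemma 7(1).

Also $|\Xi^\top q|\le S_i(q)\le2\sqrt n$, and the last trace term is at most $\delta\|\Xi\|_*\le2\delta n\sqrt d$. Hence
$$\|\Sigma_i^{1/2}\Xi\|_*\le2\sqrt n\int S_i\,d\nu_i+\varepsilon .$$
Now (3) proves (8).

### 5.5 The contradiction

Let $M=(\langle\xi_i,z_h\rangle)_{i,h\in\mathcal I}$. Fix a sample path and a set $I\subseteq\mathcal I$ of size $k$. Let $\Xi_I$ and $Z_I$ be the matrices with columns $\xi_h$ and $z_h$ for $h\in I$. For every $j\in\mathcal K$, the principal submatrix on $I$ equals
$$(\Sigma_j^{1/2}\Xi_I)^\top(\Sigma_j^{-1/2}Z_I).$$
By Markov's inequality over $j$ and by (7), some $j$ satisfies both $\|\Sigma_j^{1/2}\Xi_I\|_*\le3b$ and $\|\Sigma_j^{-1/2}Z_I\|_F^2\le CkL^9\lambda$. Thus $M$ and all its principal submatrices satisfy the hypothesis of Lemma 9 with $\Gamma=CbL^{9/2}\sqrt\lambda$.

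Keep each index of $\mathcal I$ independently with probability $\rho$, and apply Lemma 9 to the resulting submatrix. Given the sample path and that $h$ is kept, the expected value of $\ell_h$ is at most $\sqrt\rho\,S_h(z_h)$. Taking expectations and using (5), (6) and (8),
$$\frac{\rho|\mathcal I|\beta}8\le C\rho^{3/2}|\mathcal I|L^2\beta+CL^{13/2}\beta\sqrt{n\lambda}.$$
Choose $\rho=c/L^4$ so that the first term on the right is at most half the left side. Then $|\mathcal I|\le CL^{21/2}\sqrt{n\lambda}$.

Since $|\mathcal I|\ge cn/L$, we conclude that $n\le CL^{23}\lambda$. This contradicts $n\ge L^{24}\lambda$ for large $L$. Proposition 6 follows, and with it Theorem 1. ∎

## 6. Consequences for learning in games

### Players with CPT preferences

Consider a finite game. For an action $a$ of player $i$, let $C_i(a)$ be the set of beliefs about the opponents' action profile at which $a$ maximizes her CPT value. Let $D_i$ be the set of distributions on action profiles whose conditional law, given each action $a$ of hers with positive probability, lies in the convex hull of $C_i(a)$.

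Phade and Anantharam [2] show that $\bigcap_iD_i$ is the set of mediated CPT correlated equilibria. They also show that calibrated play by player $i$ drives the empirical distribution $\hat\mu_T$ of play to $D_i$.

Let $T_{\rm game}(d,\varepsilon)$ be the least $T$ with the following property. In every finite game in which her opponents have $d$ action profiles, and for any CPT preferences, player $i$ has a strategy that guarantees $\mathbb E\operatorname{dist}(\hat\mu_T,D_i)\le\varepsilon$.

**Corollary 10.** $T(d,3\varepsilon)\le T_{\rm game}(d,\varepsilon)\le T(d,\varepsilon)$. Hence the optimal worst-case convergence time over all learning rules is $\exp(\widetilde\Theta(\min\{1/\varepsilon,\sqrt d\}))$, and calibrated learning attains it.

*Proof.* Let the player use a fixed best reaction $a(p_t)$ to her forecast $p_t$. The distribution $\frac1T\sum_te_{a(p_t)}\otimes p_t$ lies in $D_i$ and is within $\mathrm{Cal}_T$ of $\hat\mu_T$. This proves the upper bound.

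For the lower bound, take expected utility, which is a special case of CPT. Let her actions form a finite Euclidean $(\varepsilon/\sqrt d)$-net of $\Delta$, with payoff $-|a-e_j|^2$ against profile $j$. Each $C_i(a)$ is then a convex Voronoi cell within $\ell_1$ distance $\varepsilon$ of $a$.

Take any $\mu\in D_i$. Let $\mu(a)$ and $\hat\mu_T(a)$ denote the probabilities of action $a$. Then
$$\|\hat\mu_T(a,\cdot)-\hat\mu_T(a)\,a\|_1\le\|\hat\mu_T(a,\cdot)-\mu(a,\cdot)\|_1+|\mu(a)-\hat\mu_T(a)|+\varepsilon\hat\mu_T(a).$$
Sum over $a$. Reading her actions as forecasts gives $\mathrm{Cal}_T\le2\operatorname{dist}(\hat\mu_T,D_i)+\varepsilon$. ∎

### Swap regret

Let $\mathcal X,\mathcal U\subset\mathbb R^d$ be compact, with $|\langle x,u\rangle|\le1$ for all $x\in\mathcal X$ and $u\in\mathcal U$. A learner chooses $x_t\in\mathcal X$ and then observes $u_t\in\mathcal U$. Her average swap regret is
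$$\frac1T\sup_{\phi:\mathcal X\to\mathcal X}\sum_t\langle\phi(x_t)-x_t,u_t\rangle .$$
This setting includes extensive-form games with $d$ sequences. Discretization gives horizons exponential in $d$, and the algorithms of [14, 15] give horizons exponential in $1/\varepsilon$.

**Corollary 11.** For all such $\mathcal X$ and $\mathcal U$, expected average swap regret $\varepsilon$ is achievable in $\exp(C\sqrt d\log^{26}(d/\varepsilon))$ rounds. For some $\mathcal X$ and $\mathcal U$, regret $1/(2d^2)$ requires $\exp(c\sqrt d)$ rounds.

*Proof.* Choose a basis $u^1,\dots,u^r\in\mathcal U$ of the span of $\mathcal U$ with maximal volume. By Cramer's rule, each $u\in\mathcal U$ equals $\sum_i\theta_iu^i$ with $|\theta_i|\le1$. Encode $u$ as the probability vector $y$ with the $2r$ entries $y_{i,\pm}=(1\pm\theta_i)/(2r)$.

Then $u=Ay$, where $Az=r\sum_i(z_{i,+}-z_{i,-})u^i$, and $|\langle x,Az\rangle|\le r\|z\|_1$ for $x\in\mathcal X$. Forecast $y_t$ using Theorem 1 at accuracy $\varepsilon/(2d)$, and play a fixed best response to $Ap_t$. The swap regret is at most $2r\,\mathrm{Cal}_T$.

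For the lower bound, take $\mathcal U=\{e_1,\dots,e_d\}$ and $\mathcal X=\{(-|p-e_j|^2/2)_{j\le d}:p\in\Delta\}$. Suppose $p$ is played $n_p$ times, with mean outcome $\bar y_p$. The swap regret equals
$$\frac1{2T}\sum_pn_p|\bar y_p-p|^2\ge\frac{\mathrm{Cal}_T^2}{2d}.$$
Apply Corollary 3 with $\varepsilon=d^{-1/2}$. ∎
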